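\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{que}[subsection]{Question}
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\DM}{\mathrm{DM}}
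\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Chow}{\mathrm{Chow}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cl}[1]{\langle #1\rangle}

\begin{document}

\title{Motivic measures and exotic affine spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the field-valued motivic measures on complex varieties,
nonzero on the affine line, whose Kapranov zeta-functions are rational
of topologically bounded degree. They are those which do not distinguish
contractible smooth affine varieties from affine spaces, and they all
factor through Chow motives. The proof rests on a description of the
kernel of Grothendieck's map from varieties to motives.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Varieties and motives}
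All varieties in this paper are over $\bbC$; they may be reducible.
We write $K_0[\cV_\bbC]$ for their Grothendieck ring, $\bbL$ for the
class of $\bbA^1$, and $\cM=K_0[\cV_\bbC][\bbL^{-1}]$. By \cite{GS},
assigning to a smooth projective variety its Chow motive with rational
coefficients gives a ring homomorphism
$$\chi:\cM\to K_0(\Chow).$$
The problem of comparing these two rings goes back to Grothendieck
\cite{Gr}. The map $\chi$ is not injective, since isogenous elliptic
curves can have different classes in $\cM$ (\cite{Ek}, \cite{Ef}).

\begin{que}\label{q1}
What is the kernel of $\chi$? Can it be described by cutting and pasting?
\end{que}

\subsection{Motivic zeta-function}
A ring homomorphism $\mu:K_0[\cV_\bbC]\to F$ is called a {\it motivic
measure}. Kapranov \cite{Ka} attached to $\mu$ and to a quasi-projective
variety $X$, with symmetric powers $X^{(n)}$, the series
$$\zeta_\mu(X,t)=\sum_{n\geq 0}\mu([X^{(n)}])\,t^n .$$
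For a smooth projective curve of genus $g$ and a field $F$ he showed
that it is a polynomial of degree at most $2g$ divided by
$(1-t)(1-\mu(\bbL)t)$, and he suggested that rationality should persist
in higher dimension. Larsen and Lunts \cite{LL1} disproved this with a
measure that kills $\bbL$. They showed later that, over $\bbQ$,
inverting $\bbL$ does not repair the conjecture \cite{LL2}.

So one asks for which measures the conjecture is true. In Kapranov's
theorem, as in the Weil conjectures, the degree of the zeta-function is
controlled by topology. With this requirement included, we answer the
question for all measures with $\mu(\bbL)\neq0$.

\begin{defn}
An {\it exotic affine space} is a smooth affine variety $V$ such that
$V(\bbC)$ is contractible. We allow $V=\bbA^n$.
\end{defn}

An exotic affine space of dimension $n\geq3$ is diffeomorphic to
$\bbR^{2n}$, by the Dimca--Ramanujam theorem (see \cite{Za}). The
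{\it degree} of a rational function will mean the larger of the degrees
of its numerator and denominator in lowest terms.

\begin{thm}\label{main}
Let $F$ be a field and let $\mu:K_0[\cV_\bbC]\to F$ be a motivic measure
with $q=\mu(\bbL)\neq0$. The following are equivalent.

(i) For every smooth quasi-projective $X$ the series $\zeta_\mu(X,t)$ is
a rational function, whose degree is bounded in terms of the
diffeomorphism type of $X(\bbC)$.

(ii) For every quasi-projective $X$ we have $\zeta_\mu(X,t)=P(t)/Q(t)$
with
$$\deg P\leq\dim H_c^{odd}(X,\bbQ),\qquad
\deg Q\leq\dim H_c^{even}(X,\bbQ).$$

(iii) $\mu([V])=q^{\dim V}$ for every exotic affine space $V$.

(iv) $q^{-\dim X}\mu([X])=q^{-\dim Y}\mu([Y])$ for every morphism
$X\to Y$ of smooth connected varieties which induces an isomorphism on
rational cohomology.

\noindent If these conditions hold, then $\mu([X])$ depends only on
$\chi([X])\in K_0(\Chow)$. Moreover, for $X$ smooth, projective and
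connected, of dimension $d$ and Euler characteristic $e$, there is
$\epsilon\in F$ such that
$$\zeta_\mu\bigl(X,1/(q^dt)\bigr)=\epsilon\, t^e\,\zeta_\mu(X,t),
\qquad \epsilon^2=q^{de}.$$
\end{thm}

Thus {\it every} measure with $q\neq0$ that sees more than rational
motives violates the bounded form of Kapranov's conjecture, and any
topological bound on the degree forces the bound familiar from the Weil
conjectures. None of the conditions mentions algebraic cycles.

\subsection{Exotic affine spaces}
Theorem \ref{main} is deduced from an answer to Question \ref{q1}. Call
two varieties {\it piecewise isomorphic} if they have finite partitions
into pairwise isomorphic locally closed subvarieties. Say that $V$ has
{\it trivial motive} if its Voevodsky motive with rational coefficients
is that of a point.

\begin{thm}\label{kernel}
The kernel of $\chi$ consists precisely of the elements
$$\bbL^r\bigl([V]-\bbL^{\dim V}\bigr),$$
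where $r\in\bbZ$ and $V$ is an exotic affine space with trivial motive.
Two varieties $X$, $Y$ satisfy $\chi([X])=\chi([Y])$ if and only if
$$(X\times\bbA^r)\sqcup\bbA^{\dim V}\quad\text{and}\quad
(Y\times\bbA^r)\sqcup V$$
are piecewise isomorphic for some such $V$ and some $r\geq0$.
\end{thm}

The closest earlier result is due to Bondarko \cite{Bo2}. He proved
that the conservativity conjecture for motives implies the rationality
of zeta-functions over $K_0(\Chow)$, and we use his argument in
Proposition \ref{ring}. The new step is Theorem \ref{mt}, which turns
motives without cohomology into contractible varieties. It gives the
implication from (i) to (iii), and it makes the other implications
unconditional. Our varieties are built by affine modifications, a tool
developed by Kaliman and Zaidenberg \cite{KZ} and used by Asok, Dubouloz
and {\O}stv{\ae}r \cite{ADO} to give smooth models of
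$\bbP^1$-suspensions. The Grothendieck ring was related to finite
motivic spectra by R\"ondigs \cite{Ro}.

We prove nothing about measures with $\mu(\bbL)=0$, or about rationality
without a bound on the degree. Rationality over $K_0(\Chow)$ itself is
also left open; see Remark \ref{conj}.

\section{Grothendieck ring of varieties and exotic affine spaces}

\subsection{Preliminaries}
We fix notation and list the standard facts that will be needed.

\medskip

\noindent A. Let $\DM$ be Voevodsky's rigid, idempotent complete category
of geometric motives over $\bbC$ with rational coefficients \cite{V1}.
Every variety $X$ has a motive $M(X)$ and a motive with compact support
$M^c(X)$. We identify $K_0(\Chow)$ with $K_0(\DM)$ by
\cite[Cor.~6.4.3]{Bo1}, so that $\chi([X])=[M^c(X)]$. A motive is
{\it acyclic} if its Betti realization is zero. Acyclic motives form a
thick tensor ideal $\cN\subset\DM$, stable under duality.

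\medskip

\noindent B. For a smooth variety $X$ with connected components $X_i$ put
$$\cl X=\sum\bbL^{-\dim X_i}[X_i]\in\cM .$$
Then $\chi(\cl X)=[M(X)^\vee]$. Bittner constructs a ring involution
$\bbD$ of $\cM$ with $\bbD[X]=\cl X$ for smooth complete $X$; under
$\chi$ it corresponds to duality. She also constructs an Euler
characteristic of pairs \cite[Cor.~3.4, Thm.~4.2]{Bi}. Their composition
extends $\cl{\ }$ to all varieties. This extension is multiplicative and
satisfies {\it excision}: if $p:K'\to K$ is proper and is an isomorphism
over the complement of a closed subvariety $Z$, then
$$\cl{K'}-\cl{p^{-1}Z}=\cl K-\cl Z.$$

\medskip

\noindent C. Throughout this section $\cA$ denotes one of the two
subcategories $0$ and $\cN$ of $\DM$. For a variety $K$ put
$$h(K)=\bigl(C_*(K(\bbC),\bbZ),\,M(K)\bigr)\in D(\bbZ)\times\DM/\cA ,$$
where $C_*$ denotes singular chains. We regard the target as a stable
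$\infty$-category, so that cones are functorial. A morphism inverted by
$h$ is an {\it $h$-equivalence}. The functor $h$ satisfies excision,
in the sense that $\cone(h(p^{-1}Z)\to h(K'))$ maps isomorphically to
$\cone(h(Z)\to h(K))$ \cite[\S4.1]{V1}. In particular, both $h$ and
$\cl{\ }$ satisfy Mayer--Vietoris for closed covers. Neither changes
when a variety is multiplied by $\bbA^1$, or when a smooth variety is
replaced by a torsor over it under a vector bundle.

\medskip

\noindent D. Let $B$ be smooth and let $g:B\to\bbA^c$ be submersive
along $Z=g^{-1}(0)$. We say that $g$ {\it cuts out} $Z$. Purity gives
$$\cone\bigl(h(B-Z)\to h(B)\bigr)\simeq h(Z)\{c\},$$
where $\{c\}$ is $[2c]$ on the first factor and $(c)[2c]$ on the second.
This isomorphism is obtained from the inclusions of the fibres $s=0,1$
in the deformation space
$\{(x,s,v)\in B\times\bbA^1\times\bbA^c: g(x)=sv\}$. It is therefore
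functorial in the pair $(B,g)$, and applies to diagrams of such pairs.

\medskip

\noindent E. Let $\cF$ be the triangulated subcategory generated by the
suspension spectra $X_+$ of representable presheaves, inside the homotopy
category of presheaves of spectra on smooth affine varieties. No
localization is performed and no retracts are added. Put
$T=\cone((\bbA^1-0)_+\to\bbA^1_+)\in\cF$. The functor $h$ induces an
exact functor on $\cF$. It kills every object that vanishes in the
stable motivic homotopy category $\SH=\SH(\bbC)$. We use two properties
of $\SH$, for $E,E'\in\cF$.

(E1) Every morphism $E\to E'$ in $\SH$, smashed with a sufficiently high
power $T^n$, is represented by a fraction
$E\wedge T^n\leftarrow E''\to E'\wedge T^n$ in $\cF$ whose first arrow is
invertible in $\SH$. Indeed, the $S^1$-stable motivic category is the
localization of our presheaf category at a set of objects of $\cF$
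\cite[\S\S2--3]{AHW}, so \cite[Thm.~2.1]{Ne} applies to it; and on compact
objects, inverting $T$ amounts to a direct limit of morphism groups
\cite[\S5]{V2}.

(E2) $\Hom_\SH(E,E')\otimes\bbQ=\Hom_\DM(M(E),M(E'))$. This is Morel's
theorem for fields in which $-1$ is a sum of squares
\cite[\S\S16.1--16.2]{CD}.

\medskip

We also need the following theorem of Levine \cite[Thm.~3]{Le}.

\begin{thm}\label{levine}
Let $X$ be a smooth variety, $N>1$ and $n\in\bbZ$. Betti realization
maps the weight zero motivic stable homotopy group
$\pi_{n,0}(X_+;\bbZ/N)$ isomorphically onto
$\pi^s_n(X(\bbC)_+;\bbZ/N)$.
\end{thm}

Both theorems of the introduction come from the next one.

\begin{thm}\label{mt}
For $a\in\cM$ the following are equivalent:

(i) $\chi(a)$ is the class of an object of $\cA$;

(ii) $a=\bbL^r(\cl V-1)$, where $r\in\bbZ$ and $V$ is an exotic affine
space such that the cone of $M(V)\to M(\pt)$ lies in $\cA$.
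\end{thm}

A {\it cell structure} on $E\in\cF$ is a sequence of morphisms
$0=E_0\to\cdots\to E_l=E$ with cones $X_{i+}[n_i]$, where the $X_i$ are
smooth and affine. Its {\it class} is $\sum(-1)^{n_i}\cl{X_i}\in\cM$.
If $E$ and $E'$ have cell structures of classes $a$ and $a'$, then the
cone of any morphism $E\to E'$ in $\cF$ has one of class $a'-a$, by the
octahedral axiom. Hence every object of $\cF$ has a cell structure.
Also $E\wedge T$ has one of class $\bbL^{-1}a$. The geometric content of
Theorem \ref{mt} is the following statement.

\begin{prop}\label{real}
Let $E\in\cF$ have a cell structure of class $a$, and suppose that
$h(E)=0$. Then there is an exotic affine space $V$ such that $V\to\pt$
is an $h$-equivalence and $\cl V-1=\bbL^{-b}a$ for some $b\geq0$.
\end{prop}

We first deduce the theorem from the proposition.

\begin{proof}[Proof of Theorem \ref{mt}]
The implication (ii)$\Rightarrow$(i) follows from B. For the converse,
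let $J\subset\cM$ be the set of elements $\bbL^ra$, where $r\in\bbZ$ and
$a$ is the class of a cell structure on some $E$ with $h(E)=0$. Taking
shifts, direct sums and smash products with $T$, we see that $J$ is a
$\bbZ[\bbL^{\pm1}]$-submodule. By Proposition \ref{real} it is enough to
show that (i) implies $a\in J$.

\medskip

\noindent{\it Step 1.} Let $\cG\subset\SH$ be the full subcategory of
objects isomorphic to $E\wedge T^{-n}$ with $E\in\cF$. For such an
object $G$ choose a cell structure on $E$, of class $b$, and put
$$\theta(G)=\bbL^nb\in\cM/J.$$
We claim that $\cG$ is triangulated, and that $\theta$ is well defined
and additive on triangles.

Let $f:G\to G'$ be a morphism, with choices $(E,n,b)$ and $(E',n',b')$.
Replacing $(E,n,b)$ by $(E\wedge T,n+1,\bbL^{-1}b)$ does not change
$\bbL^nb$. So by (E1) we may assume that $n=n'$ and that $f$ comes from a
fraction $E\leftarrow E''\to E'$. Give $E''$ a cell structure, of class
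$b''$. The cone of the first arrow vanishes in $\SH$, so $b-b''\in J$.
The cone $C$ of the second has a cell structure of class $b'-b''$, and
$\cone(f)\simeq C\wedge T^{-n}$. If $f$ is an isomorphism, then $h(C)=0$,
so $b'-b\in J$. This shows that $\theta$ is well defined. For arbitrary
$f$ we get $\theta(\cone f)=\theta(G')-\theta(G)$.

\medskip

\noindent{\it Step 2.} We claim that $\theta(G)=0$ whenever $M(G)\in\cA$.
We may assume $G=E\in\cF$. Its Betti realization $R$ is a finite spectrum
with no rational homology. Hence $R$ is killed by some $N>1$, and is a
retract of $R/N$. So it belongs to the thick subcategory generated by
the Moore spectrum modulo $N$. Let $\underline R\in\cF$ be the constant
presheaf. Theorem \ref{levine} and the five lemma, applied in both
variables, show that Betti realization gives a bijection
$\Hom_\SH(\underline R,E)\to[R,R]$.

Let $G'$ be the cone of the morphism $\underline R\to E$ corresponding
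to the identity. The Betti realization of $G'$ is zero. Also
$M(G')\simeq M(E)\in\cA$, because $M(\underline R)=0$. Writing
$G'\simeq E'\wedge T^{-n}$, we get $h(E')=0$, so $\theta(G')=0$. On the
other hand, $\underline R$ has a cell structure in which every $X_i$ is a
point. Its class is the Euler characteristic of $R$, which is $0$.
Therefore $\theta(E)=0$.

\medskip

\noindent{\it Step 3.} Let $\cP\subset\DM$ be the full subcategory of
objects isomorphic to $M(G)$ with $G\in\cG$. By (E2), every morphism
$M(G)\to M(G')$ has a nonzero multiple which lifts to $\cG$, and taking
such a multiple does not change the cone. Thus $\cP$ is triangulated.
By Step 2, $\theta(G)$ depends only on the isomorphism class of $M(G)$,
and we obtain a homomorphism $\theta:K_0(\cP)\to\cM/J$. It vanishes on
the objects of $\cP\cap\cA$.

Every object of $\DM$ is a retract of an object of $\cP$. By Thomason's
theorem \cite[\S2]{Th}, the map $K_0(\cP)\to K_0(\DM)$ is injective, and
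every motive whose class lies in its image belongs to $\cP$.

Now write $a=\sum(-1)^{m_i}\bbL^{n_i}\cl{X_i}$ with $X_i$ smooth and
affine, and put $G=\bigoplus X_{i+}[m_i]\wedge T^{-n_i}$. Then
$\theta(G)=a$ and $[M(G)]=\chi(a)^\vee$. By (i), $[M(G)]=[A]$ in
$K_0(\DM)$ for some $A\in\cA$. Hence $A\in\cP$, and the same equality
holds in $K_0(\cP)$. Applying $\theta$ gives $a\in J$.
\end{proof}

\subsection{Construction of exotic affine spaces}
To prove Proposition \ref{real} we replace $E$ successively by a singular
affine variety, by a normal crossings pair, by a morphism of smooth
varieties, and by a single smooth variety.

\begin{lemma}\label{sing}
Under the hypotheses of Proposition \ref{real} there is an affine variety
$K$ such that $K\to\pt$ is an $h$-equivalence and $\cl K=1+a$.
\end{lemma}

\begin{proof}
By Yoneda's lemma, the $i$-th attaching map of $E$ is an element of a
homotopy group of the spectrum $E_{i-1}(X_i)$. Every stable homotopy class
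is represented unstably after enough suspensions. So for large even $m$,
the object $E[m]$ is the suspension spectrum of a pointed presheaf of
spaces, obtained from the base point by attaching the cells
$X_i\times D^{n_i+m}$ along $X_i\times S^{n_i+m-1}$.

By left Kan extension we view such cell complexes as presheaves on all
affine varieties. We extend $h$ to these presheaves by colimits, with
values in ind-objects. For an affine variety $K$ let $\Sing K$ be the
presheaf $X\mapsto\Hom(X\times\Delta^\bullet,K)$, where $\Delta^n$ is the
algebraic simplex. The map $K\to\Sing K$ is an $\bbA^1$-equivalence
\cite[\S2.3]{MV}, hence an $h$-equivalence. It suffices to prove the
following: for every finite cell complex $Q$ with cells
$X_j\times D^{d_j}$, there is an $h$-equivalence $Q\to\Sing K$ with $K$
affine and $\cl K=\sum(-1)^{d_j}\cl{X_j}$.

We argue by induction. Let $Q$ be obtained from $Q'$ by attaching
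$X\times D^d$, and let $Q'\to\Sing K'$ be given. The attaching map
gives a homotopy class $S^{d-1}\to(\Sing K')(X)$. Represent it by a
simplicial map from an iterated barycentric subdivision $P$ of the
boundary of the $d$-simplex. Place the vertices of $P$ at the basis
vectors of a vector space, and let $|P|$ be the union of the affine spans
of the simplices. Compatible polynomial functions on these spans glue to
a function on $|P|$. So our simplicial map is a morphism
$$Z=X\times|P|\to K'.$$
By Mayer--Vietoris, $X\times P\to\Sing Z$ is an $h$-equivalence and
$\cl Z=(1-(-1)^d)\cl X$.

Choose a closed embedding $Z\subset\bbA^N$. It gives closed embeddings of
$Z$ into $K'\times\bbA^N$ and into $X\times\bbA^N$. Let $K$ be the affine
variety obtained by gluing these two varieties along $Z$. Multiplication
by $\bbA^N$ does not change $\Sing$ up to objectwise equivalence. We thus
have a homotopy commutative map from the diagram
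$Q'\leftarrow X\times P\to X$ to the diagram
$$\Sing(K'\times\bbA^N)\leftarrow\Sing Z\to\Sing(X\times\bbA^N),$$
which is an $h$-equivalence on each term. The homotopy pushout of the
first diagram is $Q$. That of the second maps to $\Sing K$ by an
$h$-equivalence, by Mayer--Vietoris. Finally,
$\cl K=\cl{K'}+\cl X-\cl Z=\cl{K'}+(-1)^d\cl X$.
\end{proof}

\begin{lemma}\label{frame}
Let $f:X\to Y$ be a morphism of smooth affine varieties.

(a) The total space of some vector bundle on $X$ is isomorphic over $Y$
to a subvariety of $Y\times\bbA^M$ cut out by a map
$\psi:Y\times\bbA^M\to\bbA^e$.

(b) Suppose that $f$ is a morphism over a smooth affine variety $D$.
After replacing $X$ and $Y$ by vector bundles over them, and $f$ by a
lift, there are a $D$-morphism $u:D\times\bbA^{N'}\to D\times\bbA^N$ and
a map $g:D\times\bbA^N\to\bbA^c$, with $c\geq2$, such that $g$ cuts out
$Y$, $g\circ u$ cuts out $X$, and $u|_X=f$.
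\end{lemma}

\begin{proof}
(a) Embed $X$ in $Y\times\bbA^m$ as a closed subvariety over $Y$. Embed
its normal bundle $\nu$ in a trivial bundle $\mathcal O^l$. The total
space $\tilde X$ of $\nu$ is then closed in $Y\times\bbA^{m+l}$. Its
normal bundle is an extension of the pullbacks of $\nu$ and
$\mathcal O^l/\nu$, and is therefore trivial, as $\tilde X$ is affine.
Lift a basis of the conormal bundle to functions $\psi_1,\dots,\psi_l$.
By Nakayama's lemma, $\tilde X$ is open and closed in their zero scheme.
Choose a function $\eta$ which restricts to the corresponding idempotent,
and add a variable $w$ with the equation $\eta w=1$.

(b) By (a) for $Y\to D$, we may assume that $Y$ is cut out in
$D\times\bbA^{N_0}$ by a map $g_0$; we lift $f$ by the zero section. Now
apply (a) to $f$, and extend $\psi$ to $D\times\bbA^{N_0}\times\bbA^M$.
Adding variables and setting them equal to zero, we may assume
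$e\geq2$. For $x\in D\times\bbA^{N_0}$, $w\in\bbA^M$ and $z\in\bbA^e$ put
$u(x,w)=(x,\psi(x,w))$ and $g(x,z)=(g_0(x),z)$.
\end{proof}

Let $B$ be smooth and affine, and let $g=(g_1,\dots,g_c)$ cut out
$Z\subset B$. Let $\phi$ be a section of a vector bundle $\cW$ on $B$,
whose restriction to $Z$ is transversal to the zero section and vanishes
on $Z_0\subset Z$. Define the affine scheme
$$B^\phi=\Bigl\{(x,y_1,\dots,y_c):\ x\in B,\ y_j\in\cW_x,\
\phi(x)=\sum g_j(x)y_j\Bigr\}.$$

\begin{lemma}\label{modif}
The scheme $B^\phi$ is smooth, and
\begin{align*}
\cone\bigl(h(B^\phi)\to h(B)\bigr)&\simeq
\cone\bigl(h(Z_0)\to h(Z)\bigr)\{c\},\\
\cl B-\cl{B^\phi}&=\bbL^{-c}(\cl Z-\cl{Z_0}).
\end{align*}
The isomorphism is functorial for maps $B'\to B$ along which $g$ and
$\phi$ pull back to data of the same kind. If $B$ is an affine space,
$c\geq2$, and $Z_0\to Z$ is an $h$-equivalence, then $B^\phi$ is an
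exotic affine space and $B^\phi\to\pt$ is an $h$-equivalence.
\end{lemma}

\begin{proof}
Over $B-Z$ the scheme $B^\phi$ is a torsor under a vector bundle. At a
point of $B^\phi$ with $g=0$ we have $x\in Z_0$, and the differential of
$(g,\,\phi-\sum g_jy_j)$ is $(dg,\,d\phi-\sum y_j\,dg_j)$. This is
surjective by hypothesis. Hence $B^\phi$ is smooth, and $g$ cuts out in
it the total space of $\cW^{\oplus c}|_{Z_0}$. Comparing the open parts
and the closed parts of $B^\phi$ and $B$, and using D, gives both formulas
and the functoriality.

In the last situation $B^\phi$ has the integral homology of a point. It
contains a dense open subset homotopy equivalent to $B-Z$, which is simply
connected because $c\geq2$. So $B^\phi$ is simply connected, and hence
contractible.
\end{proof}

Next let $D$ be a smooth affine variety with sections
$\phi_1,\dots,\phi_n$ of line bundles. For $k\leq n$, call a smooth affine
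variety $X$ over $D$ {\it $k$-transversal} if, for every
$S\subset\{1,\dots,k\}$, the pullback of $(\phi_i)_{i\in S}$ to $X$ is
transversal to the zero section. Denote its zero locus by $X_S$. Let
$h_k(X)$ be the total cone of the cube $S\mapsto h(X_S)$, and put
$\cl X_k=\sum_S(-1)^{|S|}\cl{X_S}$. Thus $h_0=h$ and
$$h_k(X)=\cone\bigl(h_{k-1}(X_{\{k\}})\to h_{k-1}(X)\bigr).$$

\begin{lemma}\label{induct}
Let $k\geq1$ and let $X\to Y$ be a $D$-morphism of $k$-transversal
varieties which is inverted by $h_k$. Then there is a $D$-morphism
$X'\to Y'$ of $(k-1)$-transversal varieties which is inverted by
$h_{k-1}$, such that for some $c$
$$\cl{Y'}_{k-1}-\cl{X'}_{k-1}=-\bbL^{-c}(\cl Y_k-\cl X_k).$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{frame}(b). Passing to vector bundles affects neither
transversality, nor $h_k$, nor $\cl{\ }_k$. Put $B=D\times\bbA^N$ and
$B'=D\times\bbA^{N'}$. Using the maps $g$ and $g\circ u$, form
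$$Y'=B^{\phi_k},\qquad X'=(B')^{\phi_k}.$$
Then $u$ induces a morphism $X'\to Y'$.

Let $S\subset\{1,\dots,k-1\}$. Since $Y$ is $k$-transversal, $g$ cuts out
$Y_S$ in $B_S$, and $\phi_k$ vanishes transversally on $Y_S$. In the
application below $D$ itself is $n$-transversal, and we take this as a
standing hypothesis, so that $B_S$ is smooth. Lemma \ref{modif} now shows
that $Y'_S=(B_S)^{\phi_k}$ is smooth, of codimension $|S|$ in $Y'$. So
$Y'$ is $(k-1)$-transversal. Taking total cones and alternating sums over
$S$ in Lemma \ref{modif}, we get
$$\cone\bigl(h_{k-1}(Y')\to h_{k-1}(B)\bigr)\simeq h_k(Y)\{c\},$$
$$\cl{Y'}_{k-1}=\cl D_{k-1}-\bbL^{-c}\cl Y_k.$$
The same holds for $X'$, $B'$ and $X$, compatibly with $u$. Each map
$B'_S\to B_S$ is an $h$-equivalence, being a morphism between affine
spaces over $D_S$. Thus $h_{k-1}$ inverts $u$, and both assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{real}]
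Take $K$ as in Lemma \ref{sing} and embed it as a proper closed subvariety
of $\bbA^m$. By Hironaka's theorem there is a projective morphism
$D_0\to\bbA^m$ from a smooth variety, which is an isomorphism off $K$,
such that the reduced preimage of $K$ is a simple normal crossings
divisor. Let $\phi_1,\dots,\phi_n$ be the sections defining its
components. By Jouanolou's trick there is an affine variety $D$ which is
a torsor over $D_0$ under a vector bundle. Then $D$ is $n$-transversal.
Excision and Mayer--Vietoris give
$$h_n(D)\simeq\cone\bigl(h(K)\to h(\bbA^m)\bigr)=0,\qquad
\cl D_n=1-\cl K=-a.$$
Adjoining the constant section $1$ if necessary, we may assume that $n$
is even.

Apply Lemma \ref{induct} $n$ times, starting from $\emptyset\to D$. We
obtain an $h$-equivalence $f:X\to Y$ of smooth affine varieties with
$\cl X-\cl Y=\bbL^{-b'}a$ for some $b'\geq0$. Now apply Lemma
\ref{frame}(b) to $f$ over a point. On $B=\bbA^N\times\bbA^{N'}$, with
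coordinates $(x,x')$, the map $g(x)$ cuts out $Z=Y\times\bbA^{N'}$. Put
$\phi(x,x')=x-u(x')$. Since $u$ is transversal to $Y$, the restriction of
$\phi$ to $Z$ vanishes transversally, and its zero locus $Z_0$ is the
graph of $f$. So $Z_0\to Z$ is an $h$-equivalence. By Lemma \ref{modif},
$V=B^\phi$ is an exotic affine space, $V\to\pt$ is an $h$-equivalence, and
$$\cl V-1=\bbL^{-c}(\cl X-\cl Y)=\bbL^{-b'-c}a.\qedhere$$
\end{proof}

\subsection{The varieties $V_{c,m}$}\label{susp}
One more instance of Lemma \ref{modif} will be used twice. Let $V$ be an
exotic affine space. By Lemma \ref{frame}(a), some vector bundle
$\tilde V$ over $V$ is cut out in $\bbA^M$ by a map
$\psi:\bbA^M\to\bbA^e$. For $c\geq2$ and $m\geq1$ take
$$B=\bbA^M\times\bbA^c,\qquad g=(s_1^m-1,\,s_2,\dots,s_c),\qquad
V_{c,m}=B^\psi,$$
where $s_1,\dots,s_c$ are the coordinates on $\bbA^c$. Here $Z_0\to Z$
consists of $m$ copies of $\tilde V\to\bbA^M$. So $V_{c,m}$ is an exotic
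affine space, which has trivial motive if $V$ does. Its dimension
$M+c+e(c-1)$ is {\it independent of $m$}, and
\begin{equation}\label{mult}
\cl{V_{c,m}}-1=m\,\bbL^{-c}(\cl V-1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{kernel}]
The first assertion is Theorem \ref{mt} with $\cA=0$, and it gives the
``if'' part of the second. Suppose $\chi([X])=\chi([Y])$. Apply the first
assertion to $[X]-[Y]$, multiply by a high power of $\bbL$, and replace
$V$ by its product with an affine space. This gives an equality
$\bbL^r([X]-[Y])=[V]-\bbL^n$ in $K_0[\cV_\bbC]$, with $n=\dim V$. The
group $K_0[\cV_\bbC]$ is the group completion of the monoid of varieties
up to piecewise isomorphism, which we denote by $\sim$. So for some
variety $W$
\begin{equation}\label{pw}
(X\times\bbA^r)\sqcup\bbA^n\sqcup W\ \sim\ (Y\times\bbA^r)\sqcup V\sqcup W.
\end{equation}
Take $c$ so large that $W$ is piecewise isomorphic to a constructible
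subset of $\bbA^c-0$, and write $\dim V_{c,1}=c+n+s$. Put
$U=(\bbA^c-0)\times\bbA^{n+s}$. The proof of Lemma \ref{modif} shows that
$$V_{c,1}\sim(V\times\bbA^s)\sqcup U,\qquad\text{while}\qquad
\bbA^{c+n+s}\sim\bbA^{n+s}\sqcup U.$$
By the choice of $c$ we have $U\sim(W\times\bbA^s)\sqcup U'$ for some
$U'$. Multiplying (\ref{pw}) by $\bbA^s$ and adding $U'$ to both sides, we
get
$$(X\times\bbA^{r+s})\sqcup\bbA^{c+n+s}\ \sim\
(Y\times\bbA^{r+s})\sqcup V_{c,1}.\qedhere$$
\end{proof}

Let $I\subset\cM$ be the ideal generated by the elements
$[V]-\bbL^{\dim V}$, where $V$ runs over all exotic affine spaces. Let
$\overline K$ be the quotient of $K_0(\DM)$ by the ideal of classes of
acyclic motives. Theorem \ref{mt} with $\cA=\cN$ says the following.

\begin{cor}\label{inj}
The map $\chi$ induces an injective ring homomorphism
$\cM/I\to\overline K$. In particular, $I$ contains the kernel of $\chi$.
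\end{cor}

\section{Rationality of the zeta-function}

\subsection{Zeta-functions of motives}
The series $\sum[X^{(n)}]t^n$ extends to a homomorphism
$a\mapsto\zeta(a,t)$ from the additive group of $\cM$ to $1+t\cM[[t]]$,
and $\zeta(\bbL a,t)=\zeta(a,\bbL t)$ by Totaro's lemma
\cite[Lemma 4.4]{Go}. Its linear coefficient is $a$. If $\chi(a)=[A]$
with $A\in\DM$, then
\begin{equation}\label{sym}
\chi(\zeta(a,t))=\sum_{n\geq0}[\Sym^nA]\,t^n.
\end{equation}
Indeed, the right side is multiplicative on triangles \cite{Gu}, so it is
enough to treat $a=\bbL^r[X]$ with $X$ smooth and projective. That case
is due to del Ba\~no and Navarro Aznar \cite{BN}.

Call $a\in\cM$ {\it even of rank $r$} if $\chi(a)=[A]$ for a motive $A$
whose Betti realization has dimension $r$ and lies in even degrees. In
that case $\bbD a$ is also even of rank $r$. Denote by $P_a(t)$ the image
of $\zeta(a,t)^{-1}$ in $(\cM/I)[[t]]$. The next proof follows Bondarko
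\cite{Bo2} and, for the duality, Kahn \cite{Kah}.

\begin{prop}\label{ring}
(a) If $a$ is even of rank $r$, then $P_a$ is a polynomial of degree $r$.
Its leading coefficient $\delta_a$ is a unit, and
$$P_a(t)=\delta_a\,t^r\,P_{\bbD a}(1/t).$$

(b) Every element of $\cM$ is a difference of two even elements. Hence,
over the ring $\cM/I$, the zeta-function of every variety is a quotient
of two polynomials with constant term $1$.
\end{prop}

\begin{proof}
(a) By Corollary \ref{inj} we may compute in $\overline K$. Formula
(\ref{sym}) for $A[1]$ gives $P_a(t)=\sum(-1)^i[\wedge^iA]\,t^i$. For
$i>r$ the motive $\wedge^iA$ is acyclic. For $i\leq r$ the contraction
$\wedge^iA^\vee\otimes\wedge^rA\to\wedge^{r-i}A$ has an acyclic cone.
This gives the displayed identity, and the case $i=r$ gives
$\delta_a\delta_{\bbD a}=1$.

(b) Even elements are closed under addition and under multiplication by
$\bbL^{\pm1}$. So it suffices to treat $\cl U$, where $U$ is smooth,
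affine and connected of dimension $d$. If $Z$ is a general hyperplane
section of $U$, then $Z$ is smooth and $H^i(U,Z;\bbQ)=0$ for $i\neq d$,
by the affine Lefschetz theorem \cite[Cor.~3.4.1]{Kat}. Thus
$(-1)^d(\cl U-\cl Z)$ is even, and we conclude by induction on $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $q\neq0$, the measure $\mu$ extends to $\cM$. We write
$\zeta_\mu(a,t)$ for the image of $\zeta(a,t)$. Condition (iii) says that
$\mu(I)=0$.

\medskip

\noindent(i)$\Rightarrow$(iii). Let $V$ be an exotic affine space and put
$a=\cl V-1$. The varieties $V_{3,m}$ of \ref{susp} all have the same
dimension $n\geq3$, so they are all diffeomorphic to $\bbR^{2n}$. By
(\ref{mult}),
$$\zeta_\mu(V_{3,m},t)=\frac{\zeta_\mu(a,\,q^{n-3}t)^m}{1-q^nt}.$$
The case $m=1$ shows that $\zeta_\mu(a,t)$ is rational. The degree of the
left side is bounded independently of $m$, so $\zeta_\mu(a,t)$ is
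constant. Its linear coefficient $\mu(a)$ is therefore zero.

\medskip

\noindent(iii)$\Rightarrow$(ii). Put $A=M^c(X)$, and let $m$ and $n$ be
the dimensions of $H_c^{even}(X,\bbQ)$ and $H_c^{odd}(X,\bbQ)$. These are
the even and odd dimensions of the Betti realization of $A$. For a
partition $\lambda=(\lambda_1\geq\dots\geq\lambda_{m+1})$ with
$\lambda_{m+1}>n$, the Schur functor $S_\lambda$ kills super vector spaces
of dimension $m|n$ \cite[Cor.~1.9]{De}. So $S_\lambda A$ is acyclic. By
the Jacobi--Trudi formula,
$$[S_\lambda A]=\det\bigl([\Sym^{\lambda_i-i+j}A]\bigr)_{1\leq i,j\leq m+1}.$$
Write $\zeta_\mu(X,t)=\sum z_rt^r$, with $z_r=0$ for $r<0$. By
(\ref{sym}) and Corollary \ref{inj}, $\det(z_{\lambda_i-i+j})=0$ for all
such $\lambda$.

Consider the matrix $(z_{r-j})$, with rows indexed by $r>n$ and columns
by $j=0,\dots,m$. Its minor on the rows $r_1>\dots>r_{m+1}$ is, up to
sign, the above determinant for $\lambda_i=r_i-m-1+i$. So all its maximal
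minors vanish, and there are $c_0,\dots,c_m\in F$, not all zero, with
$\sum_jc_jz_{r-j}=0$ for every $r>n$. For $Q=\sum c_jt^j$ this says that
$Q(t)\zeta_\mu(X,t)$ is a polynomial of degree at most $n$.

\medskip

\noindent(ii)$\Rightarrow$(i) is clear.

\medskip

\noindent(iii)$\Leftrightarrow$(iv). For $X\to Y$ as in (iv), the cone of
$M(X)\to M(Y)$ is acyclic. Hence $\cl Y-\cl X\in I$ by Corollary
\ref{inj}, and (iii) implies (iv). For the converse apply (iv) to
$V\to\pt$.

\medskip

Now assume these conditions. By Corollary \ref{inj}, $\mu$ vanishes on
the kernel of $\chi$. It remains to prove the functional equation. Write
$[X]=a-b$, with $a$ and $b$ even of ranks $r$ and $r'$; then $e=r-r'$.
Since $X$ is smooth and projective, we also have
$[X]=\bbL^d(\bbD a-\bbD b)$. Apply $\mu$ to the polynomials of Proposition
\ref{ring}, keeping the same notation. We obtain
$$\zeta_\mu\bigl(X,1/(q^dt)\bigr)=\frac{P_{\bbD b}(1/t)}{P_{\bbD a}(1/t)}
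=\frac{\delta_a}{\delta_b}\,t^e\,\frac{P_b(t)}{P_a(t)}
=\epsilon\,t^e\,\zeta_\mu(X,t),$$
where $\epsilon=\delta_a/\delta_b$. Using this identity twice gives
$\epsilon^2=q^{de}$.
\end{proof}

For complex-valued measures a bound on the values already forces
rationality.

\begin{cor}
Let $\mu:K_0[\cV_\bbC]\to\bbC$ be a motivic measure with
$\mu(\bbL)\neq0$. Suppose that for smooth affine $X$ the number
$|\mu([X])|$ is bounded in terms of the diffeomorphism type of $X(\bbC)$.
Then $\mu$ satisfies all the conditions of Theorem \ref{main}.
\end{cor}

\begin{proof}
For an exotic affine space $V$ the numbers $\mu(\cl{V_{3,m}})$ are bounded
as $m$ varies. By (\ref{mult}) this gives $\mu(\cl V)=1$.
\end{proof}

\begin{remark}\label{conj}
Two classical conjectures would describe the ideal $I$ further. The
conservativity conjecture says that $\cN=0$. It would give $I=\ker\chi$,
and Proposition \ref{ring} would then become Bondarko's theorem. We do
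not know whether $I=\ker\chi$.

The Hodge conjecture implies that $I$ is the kernel of the Hodge
characteristic, which takes values in the Grothendieck ring of polarizable
rational Hodge structures. Clearly $I$ lies in that kernel. Conversely,
an element of the kernel has the form $\bbL^r([X]-[Y])$, where $X$ and
$Y$ are smooth and projective with isomorphic rational Hodge structures.
If the isomorphism is algebraic, it defines a morphism of motives with
acyclic cone, and Corollary \ref{inj} applies. So under the Hodge
conjecture the measures of Theorem \ref{main} are exactly those which
depend only on rational Hodge structures.
\end{remark}

\end{document}
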